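\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{setup}[theorem]{Set-up}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
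\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trdeg}{trdeg}

\title{\textbf{The Iitaka inequality for anticanonical divisors in large characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f\colon X\to Z$ be a fibration from a smooth projective $n$-fold over a perfect field of characteristic $p$, such that the stable base locus of $-K_X$ does not dominate $Z$. We prove the Iitaka inequality for the anticanonical divisors as soon as $p$ exceeds a constant depending only on $n$. Nothing is assumed about the fibres. The main step extends Tate's theorem on quasi-elliptic fibrations to all dimensions: in large characteristic, a regular generic fibre with nef anticanonical divisor is geometrically normal and geometrically canonical.
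\end{abstract}

\tableofcontents

\section*{Introduction}

Iitaka's inequality bounds the Kodaira dimension of the total space of a fibration from below. For anticanonical divisors there is an inequality in the opposite direction, due to Chang and known as $C^-_{n,m}$.

\begin{theorem}[{\cite[Theorem 1.1]{Cha}}]
Let $f\colon X\to Z$ be a fibration of normal projective $\Q$-Gorenstein complex varieties, with $X$ klt and general fibre $\Phi$. If the stable base locus of $-K_X$ does not dominate $Z$, then
\[
\kappa(X,-K_X)\leq \kappa(\Phi,-K_\Phi)+\kappa(Z,-K_Z).
\]
\end{theorem}

In characteristic $p$, the known results require hypotheses on the fibres. Benozzo \cite{Ben} proves the inequality for regular general fibres when $Z$ is a curve, and when $X$ is a threefold and $p\geq5$. Benozzo, Brivio and Chang \cite{BBC} prove it in all dimensions under a global Frobenius splitting condition on the fibres. Both papers impose the base locus condition on a multiple of $-K_X$ prime to $p$. On the other hand, \cite[Section 5]{Ben} contains counterexamples in characteristics $2$ and $3$ whose generic fibre is regular but not geometrically normal. We show that, in each dimension, such examples occur in only finitely many characteristics.

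\begin{theorem}[$C^-_{n,m}$]\label{t-main}
For every $n$ there is a number $p_0(n)$ with the following property. Let $f\colon X\to Z$ be a fibration of normal projective varieties over a perfect field of characteristic $p>p_0(n)$, with $\dim X=n$. Assume that neither the singular locus of $X$ nor the stable base locus of $-K_X$ dominates $Z$. Then the general fibre $\Phi$ is normal, and
\[
\kappa(X,-K_X)\leq \kappa(\Phi,-K_\Phi)+\kappa(Z,-K_Z).
\]
\end{theorem}

The main difficulty is the failure of generic smoothness. By Tate's theorem \cite{Tat}, a geometrically integral regular projective curve with nef anticanonical divisor is smooth if $p\geq5$. In higher dimension one has the base change formulas of \cite{PW,JW}. Regular del Pezzo surfaces are geometrically normal for $p\geq 5$ and smooth for $p\geq 11$ \cite{PW,BT}. Wang and Zhang \cite{WZ} prove that regular surfaces with nef anticanonical divisor are geometrically integral for $p\geq7$, and ask whether they are geometrically normal for large $p$. We obtain a result in every dimension.

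\begin{theorem}\label{t-tate}
For every $n$ there is a number $p_0(n)$ with the following property. Let $Y$ be a regular projective variety over a field $K$ of characteristic $p>p_0(n)$, with $H^0(Y,\cO_Y)=K$ and $-K_Y$ nef. Assume one of the following:
\begin{itemize}
\item[(a)] $K$ is finitely generated over a perfect field $k$, and $\dim Y+\trdeg(K/k)\leq n$;
\item[(b)] $Y$ is geometrically reduced, and $\dim Y\leq n$.
\end{itemize}
Then $Y_{\overline K}$ is normal and birationally $F$-regular (Definition \ref{d-bfr}). In particular, it has canonical singularities.
\end{theorem}

Case (a) applies to every fibration from a smooth $n$-fold with relatively nef anticanonical divisor. Case (b), together with \cite[Theorem 1.2]{WZ}, answers \cite[Question 1.1(Q2)]{WZ}. The constant $p_0(n)$ is not effective, and we do not treat boundary divisors.

The core of the proof is in Section \ref{s-forms}. A bad geometric singularity yields a valuation $v$ whose log discrepancy becomes negative after an inseparable base change. We start from a very ample linear series and impose more and more vanishing along $v$. The directions in which the series has become small are the fibres of a birationally bounded fibration. As $p$ is large, these fibres have bounded resolutions, and in Section \ref{s-descent} we show that $-K_Y$ descends to one of them. The Cartier operator then prevents the series from shrinking further on these fibres. The fibres must therefore grow indefinitely, which is absurd.

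In Section \ref{s-sing} we convert this valuative statement into a Frobenius splitting property. It is weaker than strong $F$-regularity and involves no ordinarity. In Section \ref{s-iitaka} we show that it makes the relative Cartier operator a semistable tensor. Invariant polynomials then produce anticanonical sections on the base, as the Hasse invariant does for globally $F$-split fibres in \cite{DS,BBC}.

\section{Preliminaries}

\subsubsection*{Notations}
\begin{itemize}
\item A fibration is a projective morphism $f\colon X\to Z$ with $f_*\cO_X=\cO_Z$. Iitaka dimensions and base loci of Weil divisors are defined using reflexive powers.
\item We write $q=p^e$, and $F^e$ for the absolute Frobenius. The Frobenius power of an ideal $\fa$ is $\fa^{[q]}$.
\item We view $H^0(Y,D)$ inside the function field. Products and powers of subspaces denote the spans of the products.
\item Differential forms are absolute unless stated otherwise. For a divisorial valuation $v=\ord_E$ and a $j$-form $\theta$, we let $v(\theta)$ be the order of $\theta$ as a section of $\Omega^j(\log E)$. Thus $v(dg)\geq v(g)$.
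\item The log discrepancy of $v$ is $a(v)$. It equals $v(\omega)$ if $\omega$ generates the canonical sheaf at the centre of $v$.
\end{itemize}

\subsection{The Cartier Operator}

Let $\Lambda$ be a field with finite $p$-basis $x=(x_1,\dots,x_N)$. The iterated Cartier operator $C^e$ on top forms is $q^{-1}$-linear. It sends $x^\alpha\dlog x$ to $x^{\alpha/q}\dlog x$ if $q$ divides $\alpha$, and to $0$ otherwise. For a top form $\omega\neq0$ put
\[
T^e_\omega(s):=C^e(s\omega)/\omega .
\]
We use the following standard properties.
\begin{itemize}
\item[(T1)] If $Y$ is a normal or a local complete intersection variety with function field $\Lambda$, and $K_Y=\dv\omega$, then $T^e_\omega$ maps $\cO_Y(qD+(1-q)K_Y)$ to $\cO_Y(D)$ for every Cartier divisor $D$. If $(Y,\Sigma)$ has simple normal crossings, it maps $\cO_Y(qD+(1-q)(K_Y+\Sigma))$ onto $\cO_Y(D)$.
\item[(T2)] For $v$ divisorial, $v(T^e_\omega(s))\geq v(s)/q-(1-1/q)v(\omega)$.
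\item[(T3)] Let $R$ be a regular local ring whose canonical module is generated by $\omega$. Then $T^e_\omega(sR)\subseteq\fa$ if and only if $s\in\fa^{[q]}$, and $\ord T^e_\omega(s)\geq\ord(s)/q-\dim R$. If $z_1,\dots,z_c$ are part of a regular system of parameters and $\omega=dz_1\wedge\dots\wedge dz_c\wedge\eta$, then $T^e_\omega((z_1\cdots z_c)^{q-1}s)$ restricts to $T^e_\eta(s)$ on $\{z=0\}$.
\end{itemize}

\subsection{Singularities}

Let $R$ be an $F$-finite normal Gorenstein domain, and let $T^e$ be the operator of a generator of its canonical module. Let $\tau(R)$ be the test ideal. The test ideal $\tau(\fb)$ of a non-zero ideal $\fb$ is the increasing union of the ideals $T^e(\tau(R)\fb^q)$; see \cite{HY,BSTZ}. It commutes with localisation, completion and extension of a perfect ground field. For all non-zero $\fc\subseteq R$ and $\sigma\in R$,
\begin{equation}\label{e-tau}
\fc\,\tau(\fb)\subseteq\tau(\fb\fc),\qquad
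T^e(\fb^{q-1}\tau(\fb))\subseteq\tau(\fb),\qquad
\tau(\fb)\subseteq T^e(\sigma\fb^q)\ \text{ for } e\gg0 .
\end{equation}

\begin{definition}\label{d-bfr}
An $F$-finite normal Gorenstein integral scheme is \textbf{birationally $F$-regular} if it carries a non-zero ideal sheaf $\fb$ with $\fb\subseteq\tau(\fb)$.
\end{definition}

Strong $F$-regularity is the case $\fb=\cO$. By the first inclusion in \eqref{e-tau}, we can glue such ideals by multiplying them. So the condition is local, and the locus where it holds is open. It implies canonical singularities. Indeed, given $v$, take $\sigma$ with $v(\sigma)>0$. Then (T2) and $\fb\subseteq T^e(\sigma\fb^q)$ show that the integer $a(v)$ is positive.

\subsection{Large Characteristic}\label{ss-large}

In Sections \ref{s-descent}--\ref{s-sing}, every object is a sequence indexed by the natural numbers. Dimensions are fixed, and $p\to\infty$. We fix a non-principal ultrafilter and omit the index. Assertions are meant for almost all indices, and \textbf{bounded} means bounded independently of the index. In contrast, $q\gg0$, $O(1)$ and $o(1)$ refer to $q\to\infty$ at a fixed index, and carry no uniformity.

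The ultraproduct $L_\infty$ of a sequence of fields $L$ has characteristic $0$. Projective varieties, subschemes and maps are called bounded if they are given by equations of bounded degree in boundedly many variables. They correspond to objects of finite type over $L_\infty$. By spreading out, resolution, principalisation, flattening, Kawamata covers and Serre vanishing are therefore available for bounded objects, with bounded output. The resolutions obtained in this way are \emph{smooth} over $L$, even if $L$ is imperfect. Geometrically integral varieties of bounded degree are bounded, and so are effective divisors of bounded degree on a smooth bounded variety.

Degrees are taken with respect to a bounded very ample divisor $H$. If $S$ is an effective divisor on a smooth variety, then its multiplicities are at most $\deg S$, and $(\deg S)H-S$ is nef.

Finally, as in \cite{dFM}, a sequence $g\in L[[y_1,\dots,y_r]]$ has a coefficientwise limit $g_\infty\in L_\infty[[y_1,\dots,y_r]]$.

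\section{Descent of Nef Divisors}\label{s-descent}

In this section the ground field $L$ is separably closed and $F$-finite. By a \emph{b-divisor} on $G$ we mean a $\Q$-Cartier $\Q$-divisor $M$ on a normal projective birational model, identified with its pull-backs. It is \emph{integral} if all these pull-backs have integer coefficients. It \emph{descends} to a smooth model $G$ if it is the pull-back of its trace $M_G$. By the negativity lemma, a nef b-divisor satisfies $M\leq M_G$, and it descends exactly when it is trivial on all curves contracted in $G$.

Birkar \cite{Bir} proved descent to bounded models in characteristic $0$, using the minimal model program. We cannot pass to $L_\infty$ and apply his theorem, because the model carrying $M$ is not bounded.

\begin{proposition}\label{p-descent}
Let $G$ be a smooth bounded variety, and let $M$ be a nef integral b-divisor on $G$ of bounded degree. Then $M$ descends to a smooth bounded birational model of $G$.
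\end{proposition}

\begin{proof}
We use induction on $d=\dim G$, the case $d\leq1$ being trivial.

\emph{Step 1: reduction to a product.} Let $h\colon G_1\to G_2$ be a bounded generically finite surjective morphism. Pull-back and push-forward (that is, the norm) preserve nefness, integrality and boundedness of degree. If $h^*M_2$ descends to a bounded model, then so does $M_2$: make $h$ finite by flattening, and test on contracted curves. If $M_1$ is nef and $h_*M_1$ descends to a bounded model, then so does $M_1$, because $h^*h_*M_1-M_1$ is nef.

We may thus assume $G=Z\times\PP^1$, and we may replace $Z$ by any smooth bounded alteration. After adding $2(Z\times\{\infty\})$, the degree $l$ of $M$ on the generic fibre over $Z$ is at least $2$. It is bounded, so $l<p$.

\emph{Step 2: a nef vector bundle.} By \cite[Theorem 2.4]{dJ97} and \cite[3.6 and 4.1]{dJ96}, there are a regular alteration $\mu\colon Z'\to Z$ and a semistable curve $\pi\colon\cC\to Z'$ with regular total space, mapping birationally to $Z'\times\PP^1$, on which $M$ is a nef Cartier divisor. These are not bounded. The geometric fibres of $\pi$ are trees of rational curves. Hence $M$ is $\pi$-free, and
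\[
\cE:=\pi_*\omega_{\cC/Z'}(M)
\]
is locally free of rank $l-1$. It commutes with base change and does not depend on the semistable model.

On a fibre, $M$ is linearly equivalent to a reduced divisor $P$, and $H^1(\cO(-P))=H^0(\cO_P)/H^0(\cO)$. So Frobenius is injective on this group. By duality we get surjections $\pi_*\omega_{\cC/Z'}(qM)\to F^{e*}\cE$. As in \cite{Pat}, apply Fujita vanishing on the relative ample model of $M$, and then Castelnuovo--Mumford regularity. This gives a line bundle $\mathcal A$ on $Z'$ such that
\begin{equation}\label{e-gg}
F^{e*}\cE\otimes\mathcal A\ \text{ is globally generated for all } e\gg0 .
\end{equation}
In particular, $\cE$ is nef. Since $M\leq M_G$, we have $\cE\subseteq\mu^*\cE_0$, where $\cE_0$ is the direct image of $\omega_{G/Z}(M_G)$. The degree of $\det\cE_0$ is bounded above.

\emph{Step 3: descent in codimension one.} Let $w$ be a divisorial valuation of $L(Z)$. Let $O$ be the strict henselisation of its ring, with uniformiser $\varpi$. We claim that $M$ descends to a semistable model of $\PP^1$ over $O[\varpi^{1/l!}]$.

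Take a regular model over $O$ on which $M$ is Cartier, and a component $C$ of the special fibre with $M\cdot C>0$. Both $M\cdot C$ and the multiplicity of $C$ are at most $l<p$. So $C$ is geometrically reduced, and a transversal curve through a general rational point of $C$ splits into sections over $O[\varpi^{1/l!}]$. Choose three such curves for each $C$. Every component lying over $C$ meets three of the resulting sections at distinct general points. It therefore appears in the stable model of $\PP^1$ marked by these sections. Thus $M$ descends to the minimal resolution of that model, as claimed.

It follows that $\det\cE=\mu^*(\det\cE_0-\Theta)$ for an effective b-divisor $\Theta$ on $Z$ with $l!\,\Theta$ integral. The b-divisor $\det\cE_0-\Theta$ is nef. So its degree is bounded, and the support of $\Theta_Z$ is bounded. By induction, it descends to a smooth bounded model of $Z$. Make the exceptional locus and the preimage of $\Theta_Z$ a simple normal crossing divisor, and take a Kawamata cover whose ramification indices along this divisor are divisible by $l!$. Replace $Z$ by this cover. By the claim, there is now a reflexive sheaf $\cE_Z$ such that $\cE=\mu^*\cE_Z$ over the complement of a subset of codimension two. Moreover, $\det\cE=\mu^*\det\cE_Z$ everywhere.

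\emph{Step 4: descent of $\cE$.} Work over an affine open $\Spec R\subseteq Z$ that trivialises $\det\cE_Z$. The sheaves $F^{e*}\cE_Z$ are reflexive, because $Z$ is regular. Some non-zero element of $R$ multiplies $\mu_*\cO_{Z'}$ into a free submodule. It therefore multiplies every global section of $F^{e*}\cE$ into the image of $\mu^*F^{e*}\cE_Z$. By \eqref{e-gg}, there is $0\neq c\in R$ such that, inside the generic stalk,
\[
c\,F^{e*}\cE\subseteq (F^{e*}\cE_Z)\cdot\cO_{Z'}\qquad\text{for all } e\gg0 .
\]
Let $J\subseteq R$ be the image of $\bigwedge^{l-1}\cE_Z$. Taking determinants gives $c^{l-1}\in J^{[q]}\cO_{Z'}$ for all $q\gg0$, so $J=R$. Hence $\cE_Z$ is locally free. Letting $e\to\infty$ in the display gives $\cE\subseteq\mu^*\cE_Z$. Equality holds because the determinants agree.

\emph{Step 5: conclusion.} The bundle $\cE_Z$ is nef, so $\cN=\cO(l)\otimes\cO_Z(H)$ is ample on $\rho\colon\PP(\cE_Z)\to Z$. The Cartier operator
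\[
F^e_*\rho_*(\omega_{\PP(\cE_Z)}\otimes\cN^q)\to\rho_*(\omega_{\PP(\cE_Z)}\otimes\cN)=\cE_Z\otimes\det\cE_Z\otimes\omega_Z(H)
\]
is surjective, since $\PP(\cE_Z)$ is $F$-split locally over $Z$. Its source is $(d-1)$-regular for $e\gg0$. So $\cE_Z\otimes\det\cE_Z\otimes\omega_Z(dH)$ is globally generated. Consequently, the subsheaf of $\omega_{G/Z}(M_G)$ generated by $\cE_Z$ is defined by the base ideal of a linear system of bounded degree. It becomes invertible on a bounded model.

Let $\omega^{\rm st}$ be the relative dualising sheaf of the curve obtained from $\cC$ by contracting the unstable $M$-trivial components. Then $\omega^{\rm st}(M)$ has non-negative degree on every component of every fibre, so it is generated by $\cE$. We have thus shown that $\omega^{\rm st}(M)$ comes from a bounded model. Apply the same argument to $2M$, which has the same $\omega^{\rm st}$, and take the difference.
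\end{proof}

\section{Forms from the Base}\label{s-forms}

We work in the following setting, with the conventions of Section \ref{ss-large}.

\begin{setup}\label{setup}
Let $k\subseteq K$ be finitely generated extensions of an algebraically closed field $k_0$. Let $Y$ be a projective variety over $K$, with function field $\Lambda$. Suppose that:
\begin{itemize}
\item[(i)] $Y$ is regular, and $H^0(Y,\cO_Y)=K$;
\item[(ii)] $-K_Y$ is nef;
\item[(iii)] $\Lambda/k$ is a regular field extension of transcendence degree $n$.
\end{itemize}
\end{setup}

The transcendence degree of $k$ over $k_0$ need not be bounded.

\begin{theorem}\label{t-forms}
In Set-up \ref{setup}, let $c_1,\dots,c_\rho\in K$ be such that $\theta=dc_1\wedge\dots\wedge dc_\rho$ is non-zero on $Y$. Let $v$ be a divisorial valuation over $Y$ with bounded log discrepancy. Then $v(\theta)\leq a(v)$.
\end{theorem}

The proof occupies this section. Put $a=a(v)$, and \emph{assume that $v(\theta)\geq a+1$}.

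Fix a top form $\omega$ that generates $\omega_Y$ at the centre of $v$, and let $K_Y=\dv\omega$. By Fujita vanishing, there is an effective ample divisor $A$, not containing the centre of $v$, such that $A-jK_Y$ is free for all $j\geq0$. Set
\[
\Gamma_j:=H^0(Y,A-jK_Y).
\]
Then $v\geq0$ on $\Gamma_j$.

Let $K'=K(c_1^{1/p},\dots,c_\rho^{1/p})$. Since $\theta\neq0$, the scheme $Y'=Y_{K'}$ is an integral local complete intersection. Let $\Lambda'\subseteq\Lambda^{1/p}$ be its function field, and extend $v$ to it, with values in $\frac1p\Z$. Write $\omega=\theta\wedge\omega_1$, and put $\omega'=dc_1^{1/p}\wedge\dots\wedge dc_\rho^{1/p}\wedge\omega_1$. By adjunction, the divisor of $\omega'$ on $Y'$ is the pull-back of $K_Y$. The next lemma is a logarithmic form of the canonical bundle formula for inseparable covers \cite{Eke}.

\begin{lemma}\label{l-negative}
We have $v(\omega')=a-(1-1/p)v(\theta)\leq-1/2$.
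\end{lemma}

\begin{proof}
Let $\Lambda_1=\Lambda'^{\,p}=\Lambda^p(c_1,\dots,c_\rho)$. Since $v$ is divisorial, passing to graded rings preserves the degrees in the tower $\Lambda^p\subseteq\Lambda_1\subseteq\Lambda$. So there are $p$-bases $z$ of $\Lambda_1/\Lambda^p$ and $x$ of $\Lambda/\Lambda_1$ whose initial forms are $p$-bases of the graded extensions. Then $\dlog z\wedge\dlog x$ has value $0$ on $\Lambda$, and $\dlog z^{1/p}\wedge\dlog x$ has value $0$ on $\Lambda'$. Write $\theta=J\dlog z$ with $J\in\Lambda_1$, and $\omega=h\dlog z\wedge\dlog x$. Then
\[
\omega'=hJ^{1/p-1}\dlog z^{1/p}\wedge\dlog x .
\]
This proves the equality. The inequality holds because $a$ is bounded.
\end{proof}

\subsection{Admissible Series}

For a divisor $D$ on $Y$ and a real number $t$, put
\[
V_m(D,t):=\{s\in H^0(Y,mD)\mid v(s)\geq mt\}.
\]
Define $V'_m(D,t)$ in the same way on $Y'$. We call $(D,t)$ \emph{big} if, for some $m$, there is $0\neq h\in H^0(Y,mD-A)$ with $v(h)>mt$. In that case, given a divisor $N$ and a number $j$, for all $m\gg0$ there is $0\neq h\in H^0(Y,mD-N)$ with $v(h)\geq mt+j$.

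Let $\U$ be an algebraically closed extension of $k$ of infinite transcendence degree, and let
\[
\fY:=\Spec(\Lambda\otimes_k\U).
\]
This is a regular integral scheme of dimension $n$. Its closed points are the $k$-embeddings $x\colon\Lambda\to\U$, and $\Aut(\U/k)$ permutes them transitively. Non-zero elements of $\Lambda$ are units on $\fY$. For a subspace $V\subseteq\Lambda$ we write $V_\U=V\otimes_k\U$. We say that $V$ generates $m$-jets if $V_\U\to\cO_{\fY,x}/\fm_x^{m+1}$ is onto.

\begin{definition}
A pair $(D,t)$ with $t\in\Z$ is \textbf{admissible} if there is a bounded integer $C>0$ such that $(D,t+1/C)$ is big and $V_{Cm}(D,t)$ generates $m$-jets for some $m>0$.
\end{definition}

For example, $(D,t)$ is admissible if $D$ is very ample and $t\ll0$. Admissibility is preserved by taking bounded multiples, and by passing to $(D+\dv h,t-v(h))$.

\begin{lemma}\label{l-normal}
After such operations, an admissible pair has the following properties, where $V_m=V_m(D,t)$.
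\begin{itemize}
\item[(i)] The pair $(D,t+a)$ is big, and $V_m$ generates $nm$-jets for $m\gg0$.
\item[(ii)] For $q\gg0$, there is a generator $\phi_q$ of $\Hom(F^e_*\cO_\fY,\cO_\fY)$ such that $\phi_q(V_{jq,\U})\subseteq V_{j+1,\U}$ for all $j$.
\item[(iii)] The space $V_1$ contains $1$ and generates the field $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Property (i) holds for every large bounded multiple. To deduce (ii), choose $0\neq\beta\in H^0(qD-A)$ with $v(\beta)\geq q(t+a)$, and $0\neq\gamma\in\Gamma_{q-1}$. By (T1) and (T2), $T^e_\omega(\beta\gamma V_{jq})\subseteq V_{j+1}$. Let $b$ be a $p$-basis of $k$. The operator on $\fY$ attached to the relative form $\omega/\dlog b$ sends $s\otimes1$ to
\[
\sum_{0\leq\alpha_i<q}T^e_\omega(b^\alpha s)\otimes b^{-\alpha/q}.
\]
We take for $\phi_q$ its composition with multiplication by $\beta\gamma$.

By (i), $V_{2q,\U}$ surjects onto $\cO_{\fY,x}/(\fm_x^2)^{[q]}$. Applying $\phi_q$, we see that $V_3$ generates $1$-jets. We may therefore assume that $V_1$ contains $1$ and a separating transcendence basis of $\Lambda/k$. Let $\Lambda_0$ be the field generated over $k$ by this basis. By bigness, $V_q$ spans $\Lambda$ over $\Lambda_0$ for $q\gg0$. So $V_{(n+1)q}$ spans $\Lambda\otimes_k\U$ over the $q$-th powers of $\Lambda_0\otimes_k\U$. Applying $\phi_q$ again, we see that $V_{n+2}$ spans $\Lambda$ over $\Lambda_0$. Multiplying the pair by $n+2$ gives (iii).
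\end{proof}

\subsection{The Bounded Fibration}

The use of base loci at a general point to produce fibrations goes back to \cite{EKL,HK}; see also \cite{AI}. We replace differentiation by the Cartier operator, in the spirit of \cite{MS}.

Fix a closed point $x\in\fY$. Let $B_r(x)\subseteq\fY$ be the common zero locus of all $s\in V_m(D,t)_\U$, for $m\geq1$, with $\ord_xs\geq rm$. It increases with $r$. Let $d(D,t)$ be the maximum of $\dim_xB_r(x)$ over all bounded $r$. An irreducible closed subset $G\subseteq\fY$ is \textbf{$R$-isolated} for $(D,t)$ if, for some $m$, it is a component of the common zero locus of those $s\in V_m(D,t)_\U$ that vanish to order at least $Rm$ along $G$.

\begin{proposition}\label{p-fibration}
Let $(D,t)$ be admissible, and let $d=d(D,t)$. There is a field $K\subseteq L\subseteq\Lambda$, with $\Lambda/L$ regular of transcendence degree $d$, such that:
\begin{itemize}
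\item[(i)] $G=\Spec(\Lambda\otimes_{L,x}\U)$ is the only component of $B_r(x)$ through $x$, for all large bounded $r$;
\item[(ii)] $G$ is $R$-isolated for every bounded $R$;
\item[(iii)] if $(D,t)$ is as in Lemma \ref{l-normal}, then $L\cdot V_1$ defines a bounded model of $\Lambda/L$. On any smooth bounded model above it, the moving part of $L\cdot V_m$ has degree at most $Cm$ for all $m$, with $C$ bounded.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $(D,t)$ is as in Lemma \ref{l-normal}. Choose a bounded integer $r\geq1$ with $\dim_xB_r(x)=d$. Put $r_1=3r+n$ and $r_2=r_1+1$. Let $\fb$ be the ideal generated by the elements of $V_{3,\U}$ of order at least $3r$ at $x$. It vanishes on $B_r(x)$, and it is defined over the field $x(\Lambda)$.

\emph{Step 1: propagation of multiplicities.} For $q\gg0$ we have
\begin{equation}\label{e-frob}
s\in V_{q,\U},\quad \ord_xs\geq r_1q\quad\Longrightarrow\quad s\in\fb^{[q]} .
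\end{equation}
Indeed, $V_q$ generates $F^e_*\cO_\fY$, by Lemma \ref{l-normal}(i) and Nakayama's lemma. So the ideal $\phi_q(s\cO_\fY)$ is generated by $\phi_q(sV_{q,\U})\subseteq V_{3,\U}$. By (T3), these generators have order at least $3r$ at $x$, and \eqref{e-frob} follows.

Let $y\in B_r(x)$ and $c\geq1$. Applying \eqref{e-frob} to $s^{\lfloor q/cm\rfloor}$ gives
\begin{equation}\label{e-prop}
s\in V_{m,\U},\quad \ord_xs\geq r_2cm\quad\Longrightarrow\quad\ord_ys\geq cm .
\end{equation}
In particular, $B_r(y)\subseteq B_{rr_2}(x)$.

Let $G$ be a $d$-dimensional component of $B_r(x)$ through $x$. It is a component of $B_{r'}(x)$ for every bounded $r'\geq r$, so \eqref{e-prop} proves (ii). Take a closed point $y\in G$ that is generic over $\overline{x(\Lambda)}$, and an automorphism $g$ of $\U/k$ taking $x$ to $y$. The only component of $B_{rr_2}(x)$ through $y$ is $G$. Hence $g(G)=G$, and this is the only component of $B_r(y)$ through $y$. Applying $g^{-1}$, we see that $G$ is the only component of $B_r(x)$ through $x$, and that $x$ is a generic point of $G$ over its field of definition $k_G\supseteq k$. Also, the elements of $K$ are constant on $G$, because $K\subseteq V_1$.

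\emph{Step 2: the degree.} Fix $q\gg0$. Choose a finite-dimensional $k$-subspace $U\subseteq V_q$ that contains $1$, generates $\Lambda$, and has the same restriction to $G$ as $V_q$. We may also assume that $G$ is a component of the zero locus of the elements of $U_\U$ of order at least $r_1q$ at $x$. The space $U$ defines a projective model of $\fY$. Let $H_U$ be its hyperplane class, and let $\overline G$ be the closure of $G$.

Consider the systems of sections of $lH_U$ of order at least $lqr_1$ at $x$. Their volume is at least $H_U^n-(qr_1)^n$. Let $l$ be a large power of $p$. Then $\overline G$ is a component of the base locus, and by \eqref{e-frob} the base ideal is contained in $\fb^{[ql]}$ on $\fY$. Let $e(\fb)$ be the multiplicity of $\fb$ along $G$; it is $1$ if $d=n$. Intersect $n-d$ general members of the system with $d$ general members of $|lH_U|$. By B\'ezout's theorem, the moving self-intersection number of the system is at most
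\[
l^nH_U^n-(ql)^{n-d}e(\fb)\,l^d\,(H_U^d\cdot\overline G).
\]
After division by $l^n$, the moving self-intersection numbers converge to the volume, by Fujita approximation \cite{Tak}. Therefore
\begin{equation}\label{e-bezout}
e(\fb)\,(H_U^d\cdot\overline G)\leq r_1^nq^d .
\end{equation}
Let $\mathbf P_m$ be the moving part of $V_m|_G$, viewed as a nef b-divisor. We have $H_U^d\cdot\overline G=\mathbf P_q^d$ and $\mathbf P_q\geq\lfloor q/m\rfloor\mathbf P_m$. Thus \eqref{e-bezout} gives $e(\fb)\leq r_1^n$ and, if $d>0$, $\mathbf P_m\cdot\mathbf P_1^{d-1}\leq r_1^nm$.

\emph{Step 3: separability.} By uniqueness, $G$ is invariant under $\Aut(\U/x(\Lambda))$. So it is the support of an integral subscheme defined over $x(\Lambda)$, on which $\fb$ vanishes. The geometric multiplicity of this subscheme is a power of $p$, and it is at most $e(\fb)<p$. Hence it is $1$, and $k_G\subseteq x(\Lambda)$. Put $L=x^{-1}(k_G)$. Since $x$ is generic on $G$ over $k_G$, the extension $\Lambda/L$ is the function field extension of $G$ over $k_G$. It is regular, and $L$ contains $K$. This proves (i), and (iii) follows from Step 2.
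\end{proof}

\subsection{Restoring Sections}

\emph{Choose an admissible pair $(D,t_0)$ for which $d=d(D,t_0)$ is maximal}, normalised as in Lemma \ref{l-normal}. Let $L$ and $G$ be as in Proposition \ref{p-fibration}. We have $\Lambda'=\Lambda\otimes_LL'$, where $L'=LK'$. So elements of $\Lambda'$ also restrict to rational functions on $G$. We write $V|_G$ for the $\U$-span of the restrictions of the elements of $V$.

The divisor $-K_Y$ induces a nef integral b-divisor $M$ on the models of $\Lambda/L$. We claim that its degree is bounded. Take the wedge product of a top form of $k$ with the differentials of a separating transcendence basis in $V_1$, and write it as $u\omega$. Then $u\in H^0(K_Y+2nD)$, and $v(u)\geq2nt_0-a$ because $t_0\leq0$. For $j\gg0$, choose $0\neq\beta\in H^0(jD-A)$ with $v(\beta)\geq j(t_0+a)$. Then $\beta u^j\Gamma_j\subseteq V_{(2n+1)j}$. The moving part of $\Gamma_j$ is $A+jM$, so the claim follows from Proposition \ref{p-fibration}(iii).

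By Proposition \ref{p-descent}, $M$ descends to a smooth bounded model $G_0$ over the separable closure of $L$. Write $\omega=\omega_L\wedge\eta$, where $\omega_L$ is a top form of $L$, and let $K_{G_0}=\dv\eta$. Since $G_0$ is smooth over a separable extension of $L$, the coefficients of
\[
B:=K_{G_0}+M
\]
are discrepancies over $Y$. As $Y$ is regular, $B$ is effective. Its degree is bounded. From now on we regard $G_0$ over $\U$, with a bounded very ample divisor $H$.

\begin{lemma}\label{l-fibre}
There is a bounded $N$ with the following property. Let $H_2\sim NH$ and $W=H^0(G_0,H_2)$. Let $q\gg0$, let $j\leq q$, and let $g\neq0$ be a rational function on $G_0$. Assume that $\dv g+(q-j)H_2\leq S$ for an effective divisor $S$ of degree at most $q/2$. Then
\[
W\subseteq T^e_\eta\bigl(g\cdot\Gamma_{q-1}|_G\cdot W^j\bigr).
\]
\end{lemma}

\begin{proof}
Choose a bounded $b$ with $bH-B$ ample, and put $H_1=(b+d+1)H$. Choose $N$ so that $NH$ is normally generated and $H^i(NH-(i+1)H_1)=0$ for $i>0$. Then $gW^j\supseteq H^0(qH_2-S)$.

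Let $A_0$ be the trace of $A$ on $G_0$, and set
\[
\cN:=\cO_{G_0}(qH_1-(q-1)B-A_0-S).
\]
Since $qH-S$ is nef, Fujita vanishing shows that $F^e_*\cN$ is $0$-regular for $q\gg0$. Hence it is globally generated. For $\gamma\in\Gamma_{q-1}|_G$, let $S_\gamma=\dv\gamma+A_0+(q-1)M\geq0$. Then
\[
\gamma\cN=\cO_{G_0}(qH_1+(1-q)K_{G_0}-S-S_\gamma).
\]
The system $\Gamma_{q-1}$ is free on $Y$, and $M$ descends to $G_0$. So at any given point we can choose $\gamma$ such that $S_\gamma$ has multiplicity at most $\deg A_0$. Then $S+S_\gamma$ has multiplicity less than $q$ there. By (T1) and (T3), the space $U=T^e_\eta(\Gamma_{q-1}|_G\cdot H^0(\cN))$ is a base point free subspace of $H^0(H_1)$. Its Koszul complex gives $U\cdot H^0(H_2-H_1)=W$. Finally, for $w\in H^0(H_2-H_1)$ we have $w\,T^e_\eta(s)=T^e_\eta(w^qs)$ and $w^qH^0(\cN)\subseteq H^0(qH_2-S)$.
\end{proof}

The model $G_0$ is bounded over the model defined by $V_1$. So, after replacing $(D,t_0)$ by a bounded multiple, we can choose $H_2$ such that $W\subseteq V_1(D,t_0)|_G$. Let $P_m$ be the smallest divisor on $G_0$ with $V_m(D,t_0)|_G\subseteq H^0(P_m)$. Then
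\begin{equation}\label{e-Pm}
P_m\geq mH_2,\qquad \deg P_m\leq Cm,
\end{equation}
for a bounded integer $C\geq1$. Put $R=4nC$, and define
\[
t^*:=\max\{t\in\tfrac1p\Z\mid W\subseteq V'_1(D,t)|_G\}.
\]
The maximum exists, because $V'_1(D,t)=0$ for $t\gg0$.

\begin{proposition}\label{p-restore}
If $t\geq t_0$ and $G$ is $R$-isolated for $(D,t)$, then $t\leq t^*-2$.
\end{proposition}

\begin{proof}
Choose finitely many $s_i\in V_{m_1}(D,t)_\U$ that exhibit $G$ as $R$-isolated, and lift them to $V_{m_1}(D,t)\otimes_{k_0}\U$. Let $(O,I)$ be the local ring of $\Spec(\Lambda'\otimes_{k_0}\U)$ at the generic point of $G$. If $(\zeta_i)$ is a $p$-basis of $L'$, then the elements $z_i=\zeta_i\otimes1-1\otimes x(\zeta_i)$ form a regular system of parameters of $O$. Let $\fn$ be the kernel of $k\otimes_{k_0}\U\to\U$. The ideal generated by $\fn$ and the $s_i$ contains a power $I^{N_1}$.

We construct a socle generator of $O/I^{[q]}$. First choose $b\in k\otimes_{k_0}\U$ with $b\notin I^{[q]}$ and $\fn b\subseteq I^{[q]}$. Next let $\sigma$ be a product of as many $s_i$ as possible such that $b\sigma\notin I^{[q]}$. Say $\sigma\in V_m(D,t)\otimes_{k_0}\U$. Modulo $\fn$, the ideal of $G$ in $\fY$ has at most $n$ generators, and $\sigma$ lies in its $Rm$-th power. Hence
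\[
m\leq nq/R .
\]
The class of $b\sigma$ is killed by $I^{N_1}$. So for some $\alpha$ with $|\alpha|<N_1$,
\begin{equation}\label{e-socle}
z^\alpha b\sigma\equiv s_0\prod z_i^{q-1}\pmod{I^{[q]}},\qquad 0\neq s_0\in\U(G).
\end{equation}
In fact $s_0\in V_m(D,t)|_G$. To see this, write the left side as a combination of $L$-linearly independent elements of $V_m(D,t)$, with coefficients in $L'\otimes_{k_0}\U$, and expand the coefficients in $z$.

By bigness, there are $m_0$ and $0\neq h\in\Lambda$, independent of $q$, such that $hz^\alpha\in H^0(Y',m_0D-A)\otimes_{k_0}\U$ whenever $|\alpha|<N_1$. Put $j=q-m-m_0$, and consider the $\U$-span $Q$ of
\[
T^e_{\omega'}\bigl(hz^\alpha b\sigma\cdot\Gamma_{q-1}\cdot V'_1(D,t^*)^j\bigr).
\]
By (T1), (T2) and Lemma \ref{l-negative}, we have $Q\subseteq V'_1(D,t_q)\otimes_{k_0}\U$, where
\[
t_q=t^*-\frac mq(t^*-t)+\frac12-o(1).
\]
The form $\omega'$ is the wedge product of a top form of $L'$ with $\eta$. So \eqref{e-socle} and (T3) give
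\[
Q|_G\supseteq T^e_\eta(hs_0\cdot\Gamma_{q-1}|_G\cdot W^j).
\]
By \eqref{e-Pm}, the divisor $\dv(hs_0)+(q-j)H_2$ is bounded above by an effective divisor of degree at most $Cm+O(1)\leq q/4+O(1)$. Lemma \ref{l-fibre} now gives $W\subseteq Q|_G$ for $q\gg0$. Hence $t_q\leq t^*$. Letting $q\to\infty$, we obtain $t^*-t\geq R/2n\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-forms}]
By Propositions \ref{p-fibration}(ii) and \ref{p-restore}, there is a largest integer $t_1\geq t_0$ such that $G$ is $R$-isolated for $(D,t_1)$, and $t_1\leq t^*-2$. The $p$-th powers of elements of $V'_1(D,t^*)$ lie in $V_p(D,t^*)$, so this space is non-zero. Thus $(D,t)$ is big for every $t<t^*$.

We claim that $(D,t_1)$ is admissible. It remains to produce jets. Let $z_1,\dots,z_{n-d}$ now denote the equations of $G$ in $\fY$ given by a separating transcendence basis of $L/k$. Repeating the construction of \eqref{e-socle} on $\fY$, we find $\sigma\in V_m(D,t_1)_\U$, with $m\leq q$, and $\alpha$, with $|\alpha|=O(1)$, such that
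\[
z^\alpha\sigma\equiv s_0\prod z_i^{q-1}\pmod{(z_1^q,\dots,z_{n-d}^q)},\qquad s_0|_G\neq0 .
\]
Choose a closed point $y\in G$ at which $s_0$ is a unit. Choose $w_0,\dots,w_d\in V'_1(D,t^*)$ such that the functions $\xi_i=w_i/w_0$ form a separating transcendence basis of $\Lambda'/L'$. Then the $\xi_i-\xi_i(y)$ are local coordinates on $G$ at $y$. Put
\[
\sigma_1:=\prod_{i=1}^d\bigl(w_i^p-\xi_i(y)^pw_0^p\bigr)^{q/p-1}\in V_{d(q-p)}(D,t_1)_\U .
\]
The class of $z^\alpha\sigma\sigma_1$ in $\cO_{\fY,y}/\fm_y^{[q]}$ is non-zero and is killed by $\fm_y^{dp+1}$. Multiply it by a monomial of degree $O(1)$ in the coordinates at $y$ given by a fixed separating transcendence basis of $\Lambda/k$, and clear denominators by bigness. We find that $V_{(n+2)q}(D,t_1)_\U$ contains a generator of the socle of
\[
\cO_{\fY,y}/\fm_y^{[q]}=\Lambda\otimes_{k\Lambda^q}\U .
\]
Any non-zero $k\Lambda^q$-linear form on $\Lambda$ generates the dual of this Gorenstein algebra, so it does not vanish on the socle. Therefore $V_{(n+2)q}(D,t_1)$ spans $\Lambda$ over $k\Lambda^q$. In particular it generates $(q-1)$-jets, and the claim follows.

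The loci $B_r(x)$ for $(D,t_1)$ contain those for $(D,t_0)$. Since $d$ is maximal, Proposition \ref{p-fibration} applied to $(D,t_1)$ yields the same $G$. So $G$ is $2R$-isolated for $(D,t_1)$. Raise the corresponding sections to the $p$-th power, and multiply them by a non-zero element of the same degree of the series $V_\bullet(D,t^*)$. Since $(t_1+t^*)/2\geq t_1+1$, this shows that $G$ is $R$-isolated for $(D,t_1+1)$. This contradicts the choice of $t_1$.
\end{proof}

\section{Singularities of the Fibres}\label{s-sing}

We stay in Set-up \ref{setup}. Let $c_1,\dots,c_b$ be a $p$-basis of $K$, and let $K^\flat$ be the perfect closure of $K$.

\begin{proposition}\label{p-normal}
The form $\theta=dc_1\wedge\dots\wedge dc_b$ is non-zero on $Y$, and $Y_{K^\flat}$ is a normal local complete intersection.
\end{proposition}

\begin{proof}
First, a non-zero wedge product $\theta_0$ of some of the $dc_i$ cannot vanish along a prime divisor $\{z=0\}$ of $Y$. Indeed, suppose $\theta_0=z\theta_1$ with $\theta_1$ regular. Since $\theta_0$ is closed, $z$ divides $dz\wedge\theta_1$. So the logarithmic order of $\theta_0$ is at least $2$, contrary to Theorem \ref{t-forms}. It follows that any two such products that are proportional over $\Lambda$ are proportional over $H^0(Y,\cO_Y)=K$.

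Suppose that $dc_1,\dots,dc_\rho$ is a maximal linearly independent subset of the $dc_j$ in $\Omega_\Lambda$. By Cramer's rule, every $dc_j$ is a $K$-linear combination of these. Hence derivations $\partial_1,\dots,\partial_\rho$ of $\Lambda$ dual to them preserve $K$. Write $c_j=\sum_\alpha\lambda_\alpha^pc_1^{\alpha_1}\cdots c_\rho^{\alpha_\rho}$, with $\lambda_\alpha\in\Lambda$ and $0\leq\alpha_i<p$. Applying the $\partial_i$ shows that $\lambda_\alpha^p\in K$. As $K$ is algebraically closed in $\Lambda$, we get $\lambda_\alpha\in K$. Thus $\rho=b$.

So $\theta$ is non-zero and has no zeros in codimension one. This means that $Y$ is smooth over $K$ in codimension one. Since $Y_{K^\flat}$ is a local complete intersection, it is normal.
\end{proof}

\begin{proposition}\label{p-formal}
Let $(R,\fm)$ be the completed local ring of $Y_{K^\flat}$ at a point of positive codimension. Then there are $e>0$, $u\in\fm$ and a non-zero ideal $\fc\subseteq R$ such that $\fc\subseteq T^e(u\,\fc^q)$.
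\end{proposition}

\begin{proof}
\emph{Step 1: equations.} Let $\xi\in Y$ be the corresponding point, of codimension $r$. Order the $c_j$ so that $dc_{s+1},\dots,dc_b$ is a maximal linearly independent subset in $\Omega_{k(\xi)}$. Then $k(\xi)$ is separable over $K_0=k_0(c_{s+1},\dots,c_b)$. So $\widehat\cO_{Y,\xi}=k(\xi)[[y_1,\dots,y_r]]$ as a $K_0$-algebra. For $j\leq s$, write
\[
c_j=\bar c_j+g_j(y),\qquad \bar c_j\in K_0\,k(\xi)^p,\quad g_j(0)=0 .
\]
Then $\theta=dg_1\wedge\dots\wedge dg_s\wedge dc_{s+1}\wedge\dots\wedge dc_b$. By Theorem \ref{t-forms}, every $v$ centred at $\xi$ with bounded log discrepancy satisfies $\sum v(g_j)\leq a(v)$. In particular, $s\leq r$.

It also follows that $\prod g_{j,\infty}$ defines a log canonical divisor on $\Spec k(\xi)_\infty[[y]]$. Otherwise the inequality would fail for a divisor over the closed point. This failure involves finitely many blow-ups and finitely many Taylor coefficients, so it would spread out to a valuation of bounded log discrepancy.

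Let $\kappa$ be the compositum $k(\xi)K^\flat$. The completion of $k(\xi)\otimes_{K_0}K^\flat$ at the kernel of its map to $\kappa$ is regular of dimension $s$. Write it as $\kappa[[u_1,\dots,u_s]]$. The element $\delta_j=\bar c_j\otimes1-1\otimes c_j$ is a $p$-th power and lies in the maximal ideal. Since $K$ is finite and separable over $k_0(c_1,\dots,c_b)$, we have
\[
R=\kappa[[u,y]]/(g_1+\delta_1,\dots,g_s+\delta_s),\qquad \delta_j\in(u)^p .
\]
If $s=0$, then $R$ is regular, and we take $\fc=R$. So let $s\geq1$. The $\delta_j$ have limit $0$. In characteristic $0$, the image of $k(\xi)_\infty$ lies in a coefficient field of $\kappa_\infty[[u]]$. Hence $u_1\prod g_{j,\infty}$ defines a log canonical divisor on $\Spec\kappa_\infty[[u,y]]$.

\emph{Step 2: a divisor in characteristic $0$.} Take a component of $\{g_{1,\infty}=\dots=g_{s,\infty}=0\}$. By log canonicity, the $g_{j,\infty}$ form a regular system of parameters at its generic point. Choose a log resolution of our divisor and of the maximal ideal that is an isomorphism over this point. Let $P$ be the strict transform of the component, and let $\varpi$ be the residue of $du\wedge dy/\prod g_{j,\infty}$ on $P$. Then $\varpi/u_1$ has logarithmic poles.

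The fibre of $P$ over the closed point is a divisor. Its components $S$ are smooth and projective over $\kappa_\infty$, and $v_S(\varpi)\geq v_S(u_1)>0$. Let $h$ be a general homogeneous polynomial of large degree in $(u,y)$. Then
\[
\min_S\frac{v_S(\varpi)}{v_S(h)}=\frac{\alpha}{\beta}\in(0,1]
\]
for some positive integers $\alpha,\beta$. The pluricanonical form $\varpi^{\otimes\beta}/h^\alpha$ has logarithmic poles. Fix $S$ attaining the minimum. The residue $\varpi_S$ of this form is a non-zero pluricanonical form on $S$, with logarithmic poles along a simple normal crossing divisor.

\emph{Step 3: return to characteristic $p$.} The data $(S,\varpi_S,h)$ spread out to $\kappa$, and we keep the same names. The completion of $P$ along $S$ gives a solution of the limit equations in $\kappa_\infty(S)[[t]]$, at which some Jacobian minor is non-zero. Truncate this solution to a high bounded order, spread it out, and apply Hensel's lemma. We obtain a local homomorphism
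\[
\iota\colon R\to\kappa(S)[[t]] .
\]
The residue form $\varpi$ of the equations $g_j+\delta_j$ generates the canonical module of $R$, after wedging with a top form of $\kappa$. If the truncation order is large enough, then:
\begin{itemize}
\item $\iota^*(\varpi^{\otimes\beta}/h^\alpha)$ has logarithmic order $0$ and residue $\varpi_S$;
\item there are elements of $R$ of equal order in $t$ such that the ratios of their leading coefficients generate $\kappa(S)$.
\end{itemize}
In particular, $\iota$ sends a $p$-basis of the locus where the minor is invertible to a $p$-basis of $\kappa(S)((t))$. So it commutes with the Cartier operators.

Choose $q\equiv1\pmod\beta$. Put $u=h^{\alpha(q-1)/\beta}$, $\phi=T^e(u\,\cdot)$ and $w=\ord_t\circ\,\iota$. By the first property, $w(\phi(g))\geq w(g)/q$. If $w(g)\geq qj$, then the coefficient of $t^j$ in $\iota\phi(g)$ is obtained from the coefficient of $t^{qj}$ in $\iota(g)$ by the map
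\[
\phi_S=T^e_\eta\bigl((\eta^{\otimes\beta}/\varpi_S)^{(q-1)/\beta}\,\cdot\,\bigr),
\]
where $\eta$ is any top form on $S$. By (T1) and Serre vanishing, the space $W$ of sections of a sufficiently ample divisor on $S$ satisfies $W\subseteq\phi_S(W^q)$. This inclusion persists if we multiply $W$ by a rational function. By the second property, we may thus assume that $W$ consists of coefficients of $t^j$ of elements of the ideal $\fc_0=\{w\geq j\}$, for some $j$.

\emph{Step 4: the ideal.} Define $\fc_{i+1}=\phi(\fc_i^q)$. Since $\fc_1\subseteq\fc_0$, these ideals decrease. By induction, the coefficients of $t^j$ of the elements of $\fc_i$ include $W$. So $\fc_i\not\subseteq\fm^{j+1}$. Let $\fc=\bigcap\fc_i$. By Chevalley's lemma, for every $J$ we have $\fc_i\subseteq\fc+\fm^J$ for $i\gg0$. Hence $\fc\neq0$, and $\fc\subseteq\phi(\fc^q)+\phi(\fm^J)$ for every $J$. Krull's intersection theorem gives $\fc\subseteq\phi(\fc^q)$.
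\end{proof}

\begin{proof}[Proof of Theorem \ref{t-tate}]
Suppose that there is a sequence of counterexamples with $p\to\infty$. In case (a), extend $k$ to its algebraic closure and put $k_0=k$. In case (b), descend $Y$ to a finitely generated field, adjoin $k_0=\overline{\mathbb F}_p$, and put $k=K$. In both cases we are in Set-up \ref{setup}, possibly with a smaller $n$. By Proposition \ref{p-normal}, $Y_{K^\flat}$ is normal and Gorenstein. So it is not birationally $F$-regular.

Localise at a generic point of the locus where this property fails, and let $(R,\fm)$ be the completion. The property holds on the punctured spectrum of the local ring. So there are a non-zero ideal $\fb_0$ of the local ring and $N\geq1$ such that $\fm^N\fb_0\subseteq\tau(\fb_0)$. Let $\fc$ be as in Proposition \ref{p-formal}. By \eqref{e-tau}, we can choose $q_1=p^{e_1}$ with $\tau(\fb_0)\subseteq T^{e_1}(\tau(R)\,\fc\,\fb_0^{q_1})$. Put
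\[
J=Nq_1,\qquad\fb=(\fc+\fm^J)\fb_0 .
\]
This ideal is extended from the local ring. Since $J(q_1-1)=(J-N)q_1$, we have
\[
\tau(\fb)\supseteq T^{e_1}\bigl(\tau(R)\,\fc\,\fm^{J(q_1-1)}\fb_0^{q_1}\bigr)\supseteq\fm^{J-N}\tau(\fb_0)\supseteq\fm^J\fb_0 .
\]
Iterating Proposition \ref{p-formal} gives $\fc\subseteq T^e(\fm^J\fc^q)$ for some $e$. Hence
\[
\fc\fb_0\subseteq T^e(\fm^J\fc^q\fb_0^q)\subseteq T^e(\fb^{q-1}\tau(\fb))\subseteq\tau(\fb).
\]
Thus $\fb\subseteq\tau(\fb)$, which contradicts the choice of the point.
\end{proof}

\section{Proof of \texorpdfstring{$C^-_{n,m}$}{the anticanonical inequality}}\label{s-iitaka}

We no longer consider sequences, and the characteristic $p>0$ is arbitrary.

\begin{setup}\label{setup2}
Let $f\colon X\to Z$ be a fibration of normal projective varieties over an algebraically closed field $k$. Let $\overline m>0$, and let $Z_0\subseteq Z$ be a smooth dense open subset such that:
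\begin{itemize}
\item[(i)] $f$ is flat over $Z_0$, with normal Gorenstein fibres;
\item[(ii)] the global sections of $\cO_X(-\overline mK_X)$ generate it over $Z_0$.
\end{itemize}
\end{setup}

\begin{proposition}\label{p-hasse}
In Set-up \ref{setup2}, let $z'\in Z_0$ be a closed point with birationally $F$-regular fibre. Let $m\geq0$, and let $\sigma\in H^0(X,-mK_X)$ be non-zero on $X_{z'}$. Then a positive multiple of $-K_Z$ has a section that is non-zero at $z'$ and vanishes at every $z\in Z_0$ with $\sigma|_{X_z}=0$.
\end{proposition}

\begin{proof}
By \eqref{e-tau}, there are a non-zero ideal $\fb$ on $X_{z'}$ and $q>m+\overline m$ such that $\fb\subseteq T^e(\sigma\fb^q)$ locally on $X_{z'}$. For $0\leq j<\overline m$, define $l_j\geq0$ and $0\leq j'<\overline m$ by
\[
j'+m+l_j\overline m=j+q-1 .
\]
Let $A$ be a sufficiently ample Cartier divisor on $X$. Put $\cV_j=f_*\cO_X(A-jK_X)$ and $\cV=\bigoplus_j\cV_j$. These sheaves are locally free over $Z_0$ and commute with base change there. Choose a smooth open set $Z_1\supseteq Z_0$, with complement of codimension at least two, over which $f$ is flat and $\cV$ is locally free.

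Over $Z_1$, the restriction of $f$ to the smooth locus of $X$ is flat and Gorenstein. By duality, its relative Frobenius has a trace map; see \cite[Section 2]{PSZ}. The sheaves $\cV_j$ can be computed on this locus, and $F^e$ is flat on $Z_1$. We therefore get $\cO_{Z_1}$-linear maps
\[
f_*\cO_X\bigl(q(A-jK_X)+(1-q)K_X\bigr)\longrightarrow F^{e*}\cV_j\otimes\omega_Z^{1-q}.
\]
Over the points of $Z_0$ they are given by the Cartier operators of the fibres. Precompose them with the multiplication of $\cV_j^{\otimes(q-1)}\otimes\cV_{j'}$ by $\sigma\gamma$, where $\gamma$ runs through a basis of $H^0(X,-l_j\overline mK_X)$. Extending by zero on the other summands, we obtain a section
\[
\Xi\in H^0\bigl(Z_1,\ \mathcal{H}om(\cV^{\otimes q},F^{e*}\cV)^{\oplus N}\otimes\omega_Z^{1-q}\bigr).
\]
It vanishes at $z\in Z_0$ whenever $\sigma|_{X_z}=0$.

Let $V$ be the fibre of $\cV$ at $z'$, and let $V^{(q)}$ be its Frobenius twist. Put
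\[
W=\bigoplus_jH^0\bigl(X_{z'},\fb\otimes\cO(A-jK_X)\bigr)\subseteq V .
\]
We chose $A$ after $\fb$ and $q$. So we may assume that $W\neq0$, and that Serre vanishing and surjectivity of the multiplication maps apply. The sections $\gamma$ have no common zero on $X_{z'}$. Hence the inclusion $\fb\subseteq T^e(\sigma\fb^q)$ shows that the images of $W^{\otimes q}$ under the components of $\Xi(z')$ span a space containing $W^{(q)}$.

We claim that $\Xi(z')$ is semistable for the action of $GL(V)$ on $\Hom(V^{\otimes q},V^{(q)})^{\oplus N}$. If not, the Hilbert--Mumford criterion \cite{MFK} gives a one-parameter subgroup that drives it to $0$. For the corresponding grading of $V$, each component of $\Xi(z')$ maps $(V_{\geq w})^{\otimes q}$ into $(V_{>w})^{(q)}$, for every $w$. Taking $w$ maximal with $W\subseteq V_{\geq w}$ gives a contradiction.

So there is a homogeneous invariant polynomial $P$, of degree $r>0$, that does not vanish at $\Xi(z')$. By invariance, $P(\Xi)$ is a well-defined section of $\omega_Z^{r(1-q)}$ on $Z_1$. It extends to $Z$ and has the required properties.
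\end{proof}

\begin{theorem}\label{t-criterion}
In Set-up \ref{setup2}, assume that the geometric generic fibre is birationally $F$-regular. Then, for a general fibre $\Phi$,
\[
\kappa(X,-K_X)\leq\kappa(\Phi,-K_\Phi)+\kappa(Z,-K_Z).
\]
\end{theorem}

\begin{proof}
We may assume that $k$ is uncountable. Choose a countable algebraically closed subfield $k_0$ over which all the data are defined. A closed point $z\in Z$ that is generic over $k_0$ is an embedding $z\colon k_0(Z)\to k$. Its fibre is birationally $F$-regular. Proposition \ref{p-hasse} with $\sigma=1$ gives $\kappa(Z,-K_Z)\geq0$.

Let $K_1\subseteq k_0(Z)$ be the field generated by the ratios of pluri-anticanonical sections of equal degree. Its transcendence degree over $k_0$ is $\kappa(Z,-K_Z)$. Let $z$ and $z'$ be two generic points that agree on $K_1$. Then a pluri-anticanonical section of $Z$ vanishes at $z$ if and only if it vanishes at $z'$. By Proposition \ref{p-hasse}, the same pluri-anticanonical sections of $X$ vanish on $X_z$ and on $X_{z'}$.

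Let $\psi$ be the map defined by $|-mK_X|$, for $m$ sufficiently divisible. By the above, $\psi(X_z)$ is invariant under $\Aut(k/z(K_1))$. So it is defined over the algebraic closure of $z(K_1)$. Choose $x\in X_z$ generic in $X$ over $k_0$. Then
\[
\kappa(X,-K_X)=\trdeg\bigl(k_0(\psi(x))/k_0\bigr)\leq\trdeg(K_1/k_0)+\dim\psi(X_z).
\]
Finally, $\psi$ is a morphism over $Z_0$, so $\dim\psi(X_z)=\kappa(\Phi,-K_\Phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
We may assume that the ground field is algebraically closed. The generic fibre is regular, and its anticanonical divisor is semiample. By Theorem \ref{t-tate}(a), the geometric generic fibre is normal, Gorenstein and birationally $F$-regular. So we are in Set-up \ref{setup2}, and Theorem \ref{t-criterion} applies.
\end{proof}

\section{Counterexamples}

We end with examples, all known or elementary, that explain the hypotheses.

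\begin{example}
The condition on the stable base locus in Theorem \ref{t-main} is already needed for ruled surfaces \cite[Example 1.7]{Cha}. The seven-dimensional fibrations of \cite[Section 5]{Ben} satisfy all hypotheses of Theorem \ref{t-main} except the one on $p$, and they violate the inequality. So a bound on the characteristic is needed too.
\end{example}

\begin{example}
The bound in Theorem \ref{t-tate} must grow with $n$. For $p\geq3$, the hypersurface $\sum c_ix_i^p=0$ in $\PP^{p-1}_c\times\PP^{p-1}_x$ is smooth of dimension $2p-3$. Its generic fibre over $\PP_c^{p-1}$ has trivial canonical divisor and is geometrically non-reduced.
\end{example}

\begin{example}
Nefness cannot be replaced by bigness in Theorem \ref{t-tate}. For odd $p$, let $C$ be the regular projective model of $y^2=x^p-c$ over $\mathbb F_p(c)$. If $\mathcal L$ is a sufficiently ample line bundle on $C$, then $\PP(\cO_C\oplus\mathcal L)$ is a regular surface with big anticanonical divisor. It is not geometrically normal.
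\end{example}

\begin{thebibliography}{BSTZ}

\bibitem[AI]{AI} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[Ben]{Ben} M.~Benozzo, \emph{On the Iitaka conjecture for anticanonical divisors in positive characteristic}, arXiv preprint (2022).

\bibitem[BBC]{BBC} M.~Benozzo, I.~Brivio and C.-K.~Chang, \emph{On the superadditivity of anticanonical Iitaka dimension}, arXiv:2309.16580.

\bibitem[BT]{BT} F.~Bernasconi and H.~Tanaka, \emph{On del Pezzo fibrations in positive characteristic}, J. Inst. Math. Jussieu 21 (2022).

\bibitem[Bir]{Bir} C.~Birkar, \emph{Boundedness and volume of generalised pairs}, arXiv:2103.14935.

\bibitem[BSTZ]{BSTZ} M.~Blickle, K.~Schwede, S.~Takagi and W.~Zhang, \emph{Discreteness and rationality of $F$-jumping numbers on singular varieties}, Math. Ann. 347 (2010).

\bibitem[Cha]{Cha} C.-K.~Chang, \emph{Positivity of anticanonical divisors in algebraic fibre spaces}, Math. Ann. 385 (2023).

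\bibitem[DS]{DS} O.~Das and K.~Schwede, \emph{The $F$-different and a canonical bundle formula}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017).

\bibitem[dFM]{dFM} T.~de Fernex and M.~Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[dJ96]{dJ96} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[dJ97]{dJ97} A.~J.~de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).

\bibitem[EKL]{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[Eke]{Eke} T.~Ekedahl, \emph{Foliations and inseparable morphisms}, Proc. Sympos. Pure Math. 46, Part 2 (1987).

\bibitem[HY]{HY} N.~Hara and K.~Yoshida, \emph{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. 355 (2003).

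\bibitem[HK]{HK} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem[JW]{JW} L.~Ji and J.~Waldron, \emph{Structure of geometrically non-reduced varieties}, arXiv:1909.04014.

\bibitem[MFK]{MFK} D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem[MS]{MS} M.~Musta\c{t}\u{a} and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014).

\bibitem[Pat]{Pat} Zs.~Patakfalvi, \emph{Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[PSZ]{PSZ} Zs.~Patakfalvi, K.~Schwede and W.~Zhang, \emph{$F$-singularities in families}, Algebr. Geom. 5 (2018).

\bibitem[PW]{PW} Zs.~Patakfalvi and J.~Waldron, \emph{Singularities of general fibers and the LMMP}, Amer. J. Math. 144 (2022).

\bibitem[Tak]{Tak} S.~Takagi, \emph{Fujita's approximation theorem in positive characteristics}, J. Math. Kyoto Univ. 47 (2007).

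\bibitem[Tat]{Tat} J.~Tate, \emph{Genus change in inseparable extensions of function fields}, Proc. Amer. Math. Soc. 3 (1952).

\bibitem[WZ]{WZ} C.~Wang and L.~Zhang, \emph{Geometric singularities of regular surfaces with nef anti-canonical divisors over imperfect fields}, arXiv:2604.05293.

\end{thebibliography}

\end{document}
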